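# LOCALIZATION FOR KAC–MOODY ALGEBRAS AND TRANSLATION TO THE CRITICAL LEVEL

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Beilinson–Bernstein vanishing theorem for an arbitrary Kac–Moody algebra. A twisted $\mathcal D$-module on the flag variety has no higher cohomology whenever the twist is antidominant for the real roots. No equivariance or holonomicity is assumed, and the imaginary roots impose no condition. For regular weights the functor of global sections is fully faithful. The vanishing theorem covers the most singular weight $-\rho$, which has critical level in the affine case. This gives a geometric construction of the translation functors to that weight and of their adjoints, answering a question of Beilinson and Ginzburg.

**Table of Contents**

1. $\mathcal D$-modules on the flag variety
2. Homology of global sections
3. The Vanishing theorem
4. The Localization theorem
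5. Translation functors

## 0. Introduction

This paper is about the passage from $\mathcal D$-modules to representations for a Kac–Moody algebra $\mathfrak g$ of arbitrary type.

Let $X=G/B$ be the flag variety of $\mathfrak g$, a union of finite-dimensional Schubert varieties. Each weight $\lambda$ determines a category of twisted $\mathcal D$-modules on $X$. We normalize the twist so that the sections of the delta-module at the base point form the Verma module $M(\lambda)$. Call $\lambda$ *antidominant* if
$$\langle\lambda+\rho,\check\alpha\rangle\notin\{1,2,3,\dots\}\quad\text{for every positive real root }\alpha .$$
For finite-dimensional $\mathfrak g$ and such $\lambda$, the functor $\Gamma$ of global sections is exact [BB]. Beilinson and Ginzburg [BG] used this to study translation functors as twists by line bundles, above all translation to the weight $-\rho$. They asked for a geometric construction of the functors to and from this weight when $\mathfrak g$ is affine. The difficulty they pointed out is that $-\rho$ has critical level, and that negative, critical and positive levels had been attached to three different flag manifolds.

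For affine $\mathfrak g$ away from the critical level, exactness was proved by Kashiwara and Tanisaki [KT1] for $B$-equivariant modules, and by Beilinson and Drinfeld [BD, 7.15.8] for all modules. For full faithfulness in that setting see [DR]. At the critical level, Frenkel and Gaitsgory [FG1] proved exactness on the affine Grassmannian, using the Feigin–Frenkel center. They noted in [FG1], [FG2] that it fails on the affine flag variety. It does fail for all integral critical twists except $-\rho$ (up to characters of $\mathfrak g$); see Remark 3.5. In indefinite type, the results we know concern $B$-equivariant modules on the thick flag manifold [KT2].

The obstacle comes from the imaginary roots. The usual proofs use the Casimir operator and need $M(\lambda)$ to be irreducible. By [KK], for symmetrizable $\mathfrak g$ this fails as soon as $2(\lambda+\rho,\beta)=n(\beta,\beta)$ for a positive imaginary root $\beta$ and an integer $n>0$. That happens for every weight of critical level. In indefinite type it also happens for regular integral antidominant weights, for instance when $\lambda+\rho$ is itself an imaginary root.

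We show that this reducibility does not affect exactness. The following statements hold for every generalized Cartan matrix, symmetrizable or not.

- *If $\lambda$ is antidominant, every $\lambda$-twisted $\mathcal D$-module on $X$ has zero higher cohomology* (Theorem 3.1).
- *If $\lambda$ is also regular, $\Gamma$ is fully faithful* (Theorem 4.1).
- *Translation from any integral antidominant weight to $-\rho$ corresponds under $\Gamma$ to the twist by a line bundle on $X$* (Theorem 5.1).

Thus a single flag variety serves both the negative levels and the most singular weight.

The proof of vanishing does not use the center of the enveloping algebra of $\mathfrak g$. Antidominance implies that a top cohomology group $K$ of positive degree satisfies $K=\mathfrak n_-K$. This is impossible in category $\mathcal O$, but is no contradiction for a general module. We therefore show that a counterexample can be made equivariant under larger and larger subgroups. The procedure is modelled on the theory of depth of Moy and Prasad [MP]. For loop groups that theory was made categorical by Yang [Y], and was applied to exactness on the affine Grassmannian by Raskin and Yang [RY]. Here the Tits cone takes the place of the apartment, and an imaginary root measures the progress made at each step.

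We do not describe the essential image of $\Gamma$. We also prove no localization theorem at positive level, where we only compute the effect of translation on the localization functor.

The paper is organized as follows. In §1 we define the categories and prove a finiteness property of their cohomology. Section 2 contains the computation of $\mathfrak n_-$-homology. The main argument is in §3. Full faithfulness is proved in §4, and §5 treats translation functors.

## 1. $\mathcal D$-modules on the flag variety

We work over $\mathbb C$ and refer to [Ka], [Ku] for Kac–Moody algebras and groups. Fix a generalized Cartan matrix with finite index set $I$. Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n$ be the algebra defined by the Chevalley–Serre relations, completed so that $\mathfrak n=\prod_{\alpha>0}\mathfrak g_\alpha$. Put $\mathfrak b=\mathfrak h\oplus\mathfrak n$ and $\mathfrak b_-=\mathfrak h\oplus\mathfrak n_-$. Let $\mathfrak n(l)$ be the product of the root spaces of height $\ge l$.

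Write $Q_+$ for the monoid generated by the simple roots, and $\mu\le\eta$ if $\eta-\mu\in Q_+$. The Weyl group $W$ has the dot-action $w\cdot\lambda=w(\lambda+\rho)-\rho$.

All $\mathfrak g$-modules are *smooth*: each vector is killed by some $\mathfrak n(l)$. Ext groups are taken in the category $\operatorname{Mod}(\mathfrak g)$ of such modules. If $\mathfrak a$ is $\mathfrak n(l)$ or $\mathfrak b$, and $\chi$ is a continuous character of $\mathfrak a$, then
$$\operatorname{Ext}^i(\mathrm U\mathfrak g\otimes_{\mathrm U\mathfrak a}\mathbb C_\chi,\,V)=H^i(\mathfrak a,V\otimes\mathbb C_{-\chi}).\tag{1.1}$$
The right side is computed by the complex $\Lambda^\bullet\mathfrak a^*\otimes V$, where $\mathfrak a^*$ is the continuous dual.

Let $G\supset B=TN$ be the Kac–Moody group of [Ku], so that $N$ is pro-unipotent with Lie algebra $\mathfrak n$. Let $N(l)\subset N$ correspond to $\mathfrak n(l)$, and let $N_-$ be generated by the negative real root subgroups. For $g\in G$, let ${}^gV$ be $V$ with $\xi$ acting as $\operatorname{Ad}_g^{-1}\xi$.

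A weight is *integral* if it is a character of $T$; we choose $\rho$ integral. For integral $\nu$, let $\mathcal L_\nu$ be the equivariant line bundle on $X=G/B$ whose fiber at the base point $e$ has weight $\nu$. For dominant integral $\nu$, let $L(\nu)$ be the maximal integrable module of highest weight $\nu$. Fix a strictly dominant integral $\nu_0$, so that $X\subset\mathbb P(L(\nu_0))$.

Put $C_w=BwB/B$, $X_w=\overline{C_w}$ and $C^w=N_-wB/B$. We use the following standard facts [Ku, Chs. VI–VIII].

**(X1)** Let $\sigma_w$ be the coordinate of extremal weight $w\nu_0$. The open set $\Omega_w=\{\sigma_w\ne0\}$ contains $C_w$, and meets $C_u$ only if $u\ge w$. Each $\Omega_w\cap X_u$ is affine, and the $T$-weights of its functions lie in $wQ_+$.

**(X2)** The group $N_w=N\cap wN_-w^{-1}$ has dimension $\ell(w)$ and acts simply transitively on $C_w$. The map $N_w\times(C^w\cap X_u)\to\Omega_w\cap X_u$ is an isomorphism. The nonempty sets $C^w\cap X_u$ form a finite stratification of $X_u$.

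**(X3)** Over $C^w\cap X_u$, the bundle $G\to X$ has a regular section $y\mapsto\gamma(y)w$ with $\gamma(y)\in N_-$. The map $\gamma$ defines automorphisms of $\mathcal O\otimes\mathfrak n_-$ and of $\mathcal O\otimes L(\nu)$.

**(X4)** The distributions on $X$ supported at $e$ form the coalgebra $\mathrm U\mathfrak n_-$. Indeed, the functions on $\Omega_1\cap X_u$ are fractions $\sigma/\sigma_1^k$ with $\sigma\in L(k\nu_0)^*$. The map $\mathrm U\mathfrak n_-\to L(k\nu_0)$ is onto, and is bijective in any given degree for large $k$.

An *$\mathcal O$-module* on $X$ is a directed union of coherent sheaves on Schubert varieties. Its sections and cohomology are the direct limits of theirs. A sheaf or a section *lives on* $Z$ if the ideal of $Z$ kills it; the words *supported on* are meant set-theoretically.

The algebra $\mathfrak g$ acts on $\mathcal O_X=\varprojlim\mathcal O_{X_w}$ by continuous derivations. Let $\mathfrak n^\circ\subset\mathfrak b^\circ\subset\mathcal O\widehat\otimes\mathfrak g$ be the bundles with fibers $\operatorname{Ad}_g\mathfrak n\subset\operatorname{Ad}_g\mathfrak b$ at $gB$. Then $\mathfrak b^\circ/\mathfrak n^\circ=\mathcal O\otimes\mathfrak h$.

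Suppose that an $\mathcal O$-module carries a smooth $\mathfrak g$-action satisfying the Leibniz rule. We let a section $\sum f_j\otimes\xi_j$ of $\mathcal O\widehat\otimes\mathfrak g$ act by $m\mapsto\sum\xi_j(f_jm)$. This sum is finite, because some $\mathfrak n(l)$ kills $\mathcal Om$.

**Definition.** Such a sheaf is a *$\widetilde{\mathcal D}$-module* if $\mathfrak n^\circ$ acts by zero. In that case $\mathfrak h\subset\mathfrak b^\circ/\mathfrak n^\circ$ acts by endomorphisms. It is a *$\mathcal D_\lambda$-module* if $\mathfrak h$ acts through $\lambda$.

For affine $\mathfrak g$ these are the twisted right $\mathcal D$-modules of [BD], [FG1]. The group $G$ acts on these categories by twisting. Every module is the union of its submodules supported on Schubert varieties. For a module with such support, $R\Gamma$ is computed by a finite Čech complex of smooth $\mathfrak g$-modules.

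Let $\mathcal V_\lambda$ be the bundle of Verma modules on $X_w$, obtained by inducing the character $\lambda$ of $\mathfrak b^\circ$. It is locally free, $\mathfrak g$ acts on it $\mathcal O$-linearly, and its fiber at $gB$ is ${}^gM(\lambda)$.

**Lemma 1.2.** *The forgetful functor from $\mathcal D_\lambda$-modules to $\mathcal O$-modules has an exact left adjoint $\operatorname{Ind}_\lambda$. If $\mathcal F$ lives on $X_w$, then $\operatorname{Ind}_\lambda\mathcal F=\mathcal V_\lambda\otimes_{\mathcal O}\mathcal F$ as a sheaf of $\mathfrak g$-modules.*

*Proof.* Choose $l$ with $\mathfrak n(l)\subset\mathfrak n^\circ$ over $X_w$. The Leibniz rule makes $\mathrm U\mathfrak g\otimes_{\mathrm U\mathfrak n(l)}\mathcal F$ an $\mathcal O$-module. For a section $s$ of $\mathfrak b^\circ$, consider the operator $a(s)=s-\lambda(s)$. It commutes with functions, since $s$ defines the zero vector field, and $[\xi,a(s)]=a(\xi\cdot s)$. So the images of these operators span the submodule $\mathrm U\mathfrak g\cdot\sum_s a(s)\mathcal F$. The quotient is $\mathcal V_\lambda\otimes\mathcal F$, and it has the required universal property. $\square$

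Using $\mathfrak n^\circ$ in place of $\mathfrak b^\circ$, we get an exact left adjoint $\widetilde{\operatorname{Ind}}$ for $\widetilde{\mathcal D}$-modules. The Koszul complex $\Lambda^\bullet\mathfrak h\otimes\widetilde{\operatorname{Ind}}\,\mathcal F$ resolves $\operatorname{Ind}_\lambda\mathcal F$.

Let $\mathcal P\subset D^b\operatorname{Mod}(\mathfrak g)$ be the triangulated subcategory generated by the modules $\mathrm U\mathfrak g\otimes_{\mathrm U\mathfrak n(l)}\mathbb C$, $l\ge1$.

**Lemma 1.3.** (i) *If $\mathcal F$ is coherent, then $R\Gamma(\operatorname{Ind}_\lambda\mathcal F)\in\mathcal P$.*

(ii) *The highest nonzero cohomology of an object of $\mathcal P$ is a finitely generated $\mathfrak g$-module.*

(iii) *If $C\in\mathcal P$ and $V$ has countable dimension, then $\operatorname{Ext}^i(C,V)$ has countable dimension.*

*Proof.* Take $w$ and $l$ as above. Then $\mathcal E=\mathfrak b^\circ/(\mathcal O\widehat\otimes\mathfrak n(l))$ is a vector bundle of finite rank on $X_w$, on which $\mathfrak n(l)$ acts nilpotently. The relative Koszul complex, with terms
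$$\mathrm U\mathfrak g\otimes_{\mathrm U\mathfrak n(l)}(\Lambda^i\mathcal E\otimes\mathcal F),$$
is a finite resolution of $\mathcal V_\lambda\otimes\mathcal F$, as one sees from the PBW filtration. Since $X_w$ is projective, the cohomology groups of each term are induced from finite-dimensional nilpotent $\mathfrak n(l)$-modules. This proves (i).

Formula (1.1) gives (iii). It also shows that $\operatorname{Ext}^i(C,-)$ commutes with filtered direct limits of modules. Let $K=H^n(C)$ be the highest cohomology. The quotients $K/K'$ by finitely generated submodules have direct limit zero. So $C\to(K/K')[-n]$ vanishes for some $K'$, and then $K=K'$. $\square$

Identify $C_w$ with $N_w$ by (X2). For $\xi\in\mathfrak b\cap\operatorname{Ad}_w\mathfrak b$, put
$$s_\xi(n)=\operatorname{Ad}_n\xi=\sum_jf_j(n)\,\xi_j\qquad(n\in N_w),$$
where $\{\xi_j\}$ is a topological basis of $\mathfrak b$ made of weight vectors. This is a section of $\mathfrak b^\circ$ over $C_w$. Weights are extended to $\mathfrak b$ by zero on $\mathfrak n$.

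**Lemma 1.4.** *If a local section $m$ of a $\mathcal D_\lambda$-module lives on $C_w$, then $\sum f_j\,(\xi_jm)=(w\cdot\lambda)(\xi)\,m$.*

*Proof.* By definition $\sum\xi_j(f_jm)=(w\lambda)(\xi)m$, so we must compute the function $\sum\xi_j(f_j)$. We may assume that $\xi$ is a weight vector; the function then has the same weight. The weights of functions on $N_w$ lie in $-Q_+$. So the function is zero if $\xi\in\mathfrak n$, and constant if $\xi\in\mathfrak h$. In the second case its value at $n=1$ is the sum of $\beta(\xi)$ over the roots $\beta$ of $N_w$, which is $(\rho-w\rho)(\xi)$. $\square$

## 2. Homology of global sections

In this section $\lambda$ is antidominant, and $E$ is one of the $\mathfrak b_-$-modules $L(\nu)$ or $\mathfrak n_-L(\nu)$. Before §5 we need only $E=L(0)=\mathbb C$. The Chevalley chain complex $C_\bullet(\mathfrak n_-,-)$ is placed in cohomological degrees $\le0$.

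**Lemma 2.1.** *The group $H_i(\mathfrak n_-,{}^vM(\lambda)\otimes E)$ vanishes for $i\ne\ell(v)$. For $i=\ell(v)$ it is the $\mathfrak h$-module $\mathbb C_{v\cdot\lambda}\otimes E$.*

*Proof.* We use induction on $\ell(v)$, assuming the antidominance condition only for the roots $\alpha>0$ with $v\alpha<0$. For $v=1$, the module $M(\lambda)\otimes E$ is free over $\mathrm U\mathfrak n_-$, and the claim is clear.

Let $v=us$, where $s$ is the reflection in a simple root $\alpha$ and $\ell(u)=\ell(v)-1$. The pair $(u,s\cdot\lambda)$ satisfies the hypothesis. Let $f$ span $\mathfrak g_{-\alpha}$. There is an exact sequence, familiar from the theory of twisting functors,
$$0\to M(s\cdot\lambda)\to M(s\cdot\lambda)[f^{-1}]\to{}^sM(\lambda)\to0 .$$
For $\mathfrak{sl}_2$ it holds because $M(\lambda)$ is simple. In general it is induced from the minimal parabolic subalgebra attached to $\alpha$.

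Twist the sequence by $u$ and tensor it with $E$. The element $\operatorname{Ad}_uf$ lies in $\mathfrak n_-$ and acts locally nilpotently on $\mathfrak n_-$ and on $E$. So it acts invertibly on the Chevalley complex of the middle term. This action is also homotopic to zero, so that complex is acyclic. Hence
$$H_i(\mathfrak n_-,{}^vM(\lambda)\otimes E)=H_{i-1}(\mathfrak n_-,{}^uM(s\cdot\lambda)\otimes E).\qquad\square$$

**Proposition 2.2.** *Let $\mathcal F$ be coherent. The complex $C_\bullet(\mathfrak n_-,R\Gamma(\operatorname{Ind}_\lambda\mathcal F)\otimes E)$ has no cohomology in positive degrees. The algebra $\mathfrak h$ acts locally finitely on its cohomology, with generalized weights of the form $v\cdot\lambda+\nu'$, where $v\in W$ and $\nu'$ is a weight of $E$.*

*Proof.* Let $\mathcal F$ live on $Z=X_w$. Our complex is $R\Gamma(Z,\mathcal F\otimes\mathcal C)$, where $\mathcal C=C_\bullet(\mathfrak n_-,\mathcal V_\lambda\otimes E)$ is a complex of flat $\mathcal O_Z$-modules.

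Put $Y_v=C^v\cap Z$. The map $\gamma$ of (X3) gives an isomorphism
$$\mathcal C|_{Y_v}\simeq\mathcal O_{Y_v}\otimes C_\bullet(\mathfrak n_-,{}^vM(\lambda)\otimes E).$$
It respects the action of $\mathfrak h$ up to homotopy, since $\operatorname{Ad}_\gamma h-h$ is a section of $\mathcal O\otimes\mathfrak n_-$.

Let $\mathcal G$ be quasi-coherent on $Y_v$. By Lemma 2.1, $\mathcal G\otimes\mathcal C$ has cohomology only in degree $-\ell(v)$, with weights as in the statement. Filtering by powers of the ideal of $Y_v$, we get the same conclusion for any $\mathcal G$ on $\Omega_v\cap Z$ that is supported on $Y_v$.

Let $j_v:\Omega_v\cap Z\to Z$ be the inclusion. In the derived category, $\mathcal F$ is an iterated extension of the shifted local cohomology sheaves $j_{v*}\mathcal H^k_{Y_v}(\mathcal F)[-k]$. By (X2), $Y_v$ is cut out by $\ell(v)$ equations, so only $k\le\ell(v)$ occur. Since $\Omega_v\cap Z$ is affine, each of these sheaves contributes to $R\Gamma(Z,\mathcal F\otimes\mathcal C)$ only in degree $k-\ell(v)\le0$. $\square$

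## 3. The Vanishing theorem

**Vanishing theorem 3.1.** *Let $\lambda$ be antidominant. Then $H^i(X,\mathcal M)=0$ for every $\mathcal D_\lambda$-module $\mathcal M$ and every $i>0$. In particular, $\Gamma$ is exact on $\mathcal D_\lambda$-modules.*

The proof occupies this section. Fix an antidominant $\lambda$.

For $J\subset I$ of finite type, let $P_J=G_J\ltimes N^J$ be the standard parabolic subgroup. Let $P$ be a connected closed subgroup of some $P_J$ that is *open*, meaning that it contains some $N(l)$.

A $\mathcal D_\lambda$-module is *weakly $P$-equivariant* if it is a union of $P$-equivariant coherent sheaves and the action map of $\mathfrak g$ is $P$-equivariant. For $\xi\in\mathfrak p$, let $\partial(\xi)$ be the action of $\xi$ obtained by differentiating the $P$-action, minus its action as an element of $\mathfrak g$. Then $\partial$ is an action of $\mathfrak p$ by endomorphisms of the $\mathcal D_\lambda$-module. The module is *$P$-equivariant* if $\partial=0$.

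If $\mathcal F$ is a $P$-equivariant coherent sheaf, then $\operatorname{Ind}_\lambda\mathcal F$ is weakly $P$-equivariant, and $\partial$ vanishes on $\mathfrak n(l)$ for large $l$.

**Definition.** An open subgroup $U\subset N$ is *bad* if some $U$-equivariant $\mathcal D_\lambda$-module has nonzero higher cohomology.

An open subgroup of a bad group is bad. So is any conjugate of a bad group that lies in $N$.

If the theorem fails, then some $N(l)$ is bad. To see this, choose a Schubert variety $Z$ that supports a counterexample. Let $n>0$ be maximal such that $H^n$ is nonzero on modules supported on $Z$. Then $H^n$ is right exact on these modules, so $H^n(\operatorname{Ind}_\lambda\mathcal F)\ne0$ for some coherent $\mathcal F$. This module is $N(l)$-equivariant for large $l$.

**Lemma 3.2.** *Let $U$ be a bad group that is normal in $P$. There exist $n>0$ and a weakly $P$-equivariant $\mathcal D_\lambda$-module $\mathcal M$ with $\partial(\mathfrak u)=0$, such that $K=H^n(X,\mathcal M)$ has the following properties.*

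(i) *$K$ is a nonzero finitely generated $\mathfrak g$-module.*

(ii) *$K=\mathfrak n_-K$.*

(iii) *For $a_1,\dots,a_k\in\mathrm U(\mathfrak p/\mathfrak u)$, acting through $\partial$, we have $H^n(\mathcal M/\sum a_j\mathcal M)=K/\sum a_jK$.*

*Proof.* Choose a $P$-stable Schubert variety $Z$ that supports a $U$-equivariant module with higher cohomology. Let $\mathcal A$ be the abelian category of $U$-equivariant modules supported on $Z$. Let $n>0$ be maximal such that $H^n\ne0$ on $\mathcal A$. Then $H^n$ is right exact on $\mathcal A$.

A $U$-equivariant coherent sheaf supported on $Z$ lives on a $P$-stable thickening $Z'$ of $Z$. It is a quotient of $F\otimes\mathcal L_{k\nu_0}|_{Z'}$, for some $k$ and some finite-dimensional $U$-module $F$. Since $P/U$ is affine, $F$ is a quotient of the restriction of a finite-dimensional $P$-module. So every object of $\mathcal A$ is a quotient of a direct sum of modules
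$$\mathcal M=\operatorname{Ind}_\lambda\mathcal F\big/\partial(\mathfrak u)\operatorname{Ind}_\lambda\mathcal F,$$
where $\mathcal F$ is coherent, $P$-equivariant and supported on $Z$. Choose one with $K=H^n(\mathcal M)\ne0$. The operators $a_j$ commute with $U$, so right exactness gives (iii).

Let $\partial$ vanish on $\mathfrak n(l)\subset\mathfrak u$, and consider the finite complex
$$\mathcal K=C_\bullet(\mathfrak u/\mathfrak n(l),\operatorname{Ind}_\lambda\mathcal F),$$
formed using $\partial$. It is weakly $U$-equivariant for the diagonal action. By Cartan's homotopy formula, its cohomology sheaves belong to $\mathcal A$. They lie in degrees $\le0$, and the one in degree $0$ is $\mathcal M$. Hence $K$ is the highest cohomology of $R\Gamma(\mathcal K)$, and it lies in degree $n$.

The terms of $\mathcal K$ are finite sums of copies of $\operatorname{Ind}_\lambda\mathcal F$. So Lemma 1.3 gives (i). The degree $n$ cohomology of $C_\bullet(\mathfrak n_-,R\Gamma(\mathcal K))$ is $K/\mathfrak n_-K$, and it vanishes by Proposition 2.2. $\square$

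The next proposition enlarges a bad group.

**Proposition 3.3.** *Let $U'\subset U$ be open subgroups of $N$, both normal in $B$, with $U/U'$ abelian. If $U'$ is bad, then $U'\cdot(U\cap wNw^{-1})$ is bad for some $w\in W$.*

*Proof.* Apply Lemma 3.2 to the pair $U'\subset U$. By (i), $K$ has a simple quotient as a module over $\mathrm U\mathfrak g\otimes S(\mathfrak u/\mathfrak u')$. This quotient has countable dimension. By Dixmier's form of Schur's lemma, $\mathfrak u/\mathfrak u'$ acts on it by a character $\chi$. By (iii), the module
$$\mathcal M_\chi=\mathcal M\Big/\sum_{\xi\in\mathfrak u}(\partial(\xi)-\chi(\xi))\mathcal M$$
has $H^n\ne0$. It is weakly $U$-equivariant, with $\partial=\chi$.

Take a nonzero $U$-stable coherent subsheaf $\mathcal F\subset\mathcal M_\chi$. Let $w$ be maximal such that $C_w$ meets its support. By (X1), the part of the support in $\Omega_w$ is a closed $U$-stable subset of $C_w$. So the sections of $\mathcal F$ over $\Omega_w$ that live on $C_w$ form a nonzero algebraic $U$-module. Since $U$ is pro-unipotent, there is an invariant section $m\ne0$. It satisfies $\xi m=-\chi(\xi)m$ for $\xi\in\mathfrak u$.

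For $\xi\in\mathfrak u\cap\operatorname{Ad}_w\mathfrak n$, the section $s_\xi$ takes values in $\mathfrak u$, and Lemma 1.4 gives $\chi(s_\xi)\,m=0$. Let $g\in N_w$ correspond to a point of the support of $m$. Then $\chi\circ\operatorname{Ad}_g$ vanishes on $\mathfrak u\cap\operatorname{Ad}_w\mathfrak n$, and it also vanishes on $\mathfrak u'$. So the twist of $\mathcal M_\chi$ by $g^{-1}$ is equivariant under $U'\cdot(U\cap wNw^{-1})$. $\square$

We have no control over the element $w$. However, $wNw^{-1}$ always contains all positive imaginary root spaces, and this is enough.

**Proposition 3.4.** *If there is a bad group, then $N^J$ is bad for some $J$ of finite type.*

*Proof.* For any $J\subset I$, let $\Delta_J$ be the set of positive roots supported on $J$. Regard $x\in\mathbb R^J$ as a linear function on these roots, with $\alpha_i(x)=x_i$. Put
$$A_J=\{x\in\mathbb R_{\ge0}^J:\ \{i:x_i=0\}\text{ is of finite type}\}.$$
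For $x\in A_J$ and $r\in\mathbb R$, only finitely many $\alpha\in\Delta_J$ satisfy $\alpha(x)\le r$.

Define open subgroups $U_x^+\subset U_x$ of $N$ by their roots. Both contain all positive roots outside $\Delta_J$. A root $\alpha\in\Delta_J$ belongs to $U_x$ if $\alpha(x)\ge1$, and to $U_x^+$ if $\alpha(x)>1$. These groups are normal in $B$, and $U_x/U_x^+$ is abelian. Put
$$S_J=\{x\in A_J:\ U_x^+\text{ is bad}\}.$$

The set $S_J$ is closed in $A_J$. Indeed, if $x'\in A_J$ is near $x$, then $x'_i\ge(1-\epsilon)x_i$ for all $i$, with $\epsilon$ small. The values $\alpha(x)$ that exceed $1$ are bounded away from $1$. Hence $U_x^+\subset U_{x'}^+$.

Since some $N(l)$ is bad, $S_I$ contains the point $(1/l,\dots,1/l)$. Choose a minimal $J$ with $S_J\ne\emptyset$. Then $S_J\subset[0,1]^J$: if $x_i>1$, the group $U_x^+$ does not change when $i$ is removed from $J$. If $J$ is of finite type, then $N^J$ is an open subgroup of every $U_x^+$, and we are done.

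Suppose that $J$ is of infinite type. Recall that a subset of $I$ supports an imaginary root exactly when it is of infinite type, and that $W$ preserves the set of positive imaginary roots [Ka, Ch. 5]. Take $x_0\in S_J$. There is $c>0$ with $\beta(x_0)\ge c$ for all imaginary $\beta\in\Delta_J$. The set
$$\Sigma=\{x\in[0,1]^J:\ \beta(x)\ge c\text{ for all imaginary }\beta\in\Delta_J\}$$
is compact and contained in $A_J$. So $S_J\cap\Sigma$ is compact and nonempty. Fix an imaginary root $\delta\in\Delta_J$, and let $x$ maximize $\delta$ on $S_J\cap\Sigma$.

By Proposition 3.3, the group
$$U''=U_x^+\cdot(U_x\cap wNw^{-1})$$
is bad for some $w$. Put $J_0=\{i:x_i=0\}$. The finite group $W_{J_0}$ normalizes $U_x$ and $U_x^+$. So after conjugating $U''$ we may assume that $w^{-1}\alpha_i>0$ for all $i\in J_0$.

Define $z\in\mathbb R^J$ by $\alpha(z)=\operatorname{ht}(w^{-1}\alpha)$, and put $x'=x+tz$ for small $t>0$. All coordinates of $x'$ are positive, so $x'\in A_J$.

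We claim that $U_{x'}^+\subset U''$. The finitely many roots with $\alpha(x)<1$ still satisfy $\alpha(x')<1$. A root with $\alpha(x)=1$ and $\alpha(x')>1$ has $w^{-1}\alpha>0$, so it belongs to $U''$. A root with $\alpha(x)>1$ belongs to $U_x^+$. This proves the claim, and so $x'\in S_J\subset[0,1]^J$.

Finally, $\beta(z)>0$ for every imaginary $\beta\in\Delta_J$. Hence $x'\in\Sigma$ and $\delta(x')>\delta(x)$. This contradicts the choice of $x$. $\square$

*Proof of Theorem 3.1.* Suppose that the theorem fails. By Proposition 3.4, $N^J$ is bad for some $J$ of finite type. Apply Lemma 3.2 to $N^J\subset P_J$. The resulting $\mathfrak g$-module $K$ has a compatible algebraic action of $P_J$. It also has an action $\partial$ of the finite-dimensional reductive algebra $\mathfrak g_J$, which commutes with $\mathfrak g$.

Since $K$ is finitely generated, Schur's lemma gives a maximal ideal $\mathfrak m$ of the center of $\mathrm U\mathfrak g_J$ with $K'=K/\partial(\mathfrak m)K\ne0$. By [BB], a $\mathfrak g_J$-module with a central character is the space of sections of its localization on the flag variety of $G_J$, for a suitable twist. So the localization of $K'$ is nonzero. It is a $G_J$-equivariant quasi-coherent sheaf, and hence its fiber at the base point is nonzero. This fiber is
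$$K''=K'\Big/\sum_{b\in\mathfrak b\cap\mathfrak g_J}(\partial(b)-\zeta(b))K'$$
for some weight $\zeta$.

The group $B$ acts algebraically on $K''$, and its differential differs from the action of $\mathfrak b\subset\mathfrak g$ by the character $\zeta$. Thus $K''$ is a nonzero finitely generated $\mathfrak g$-module, semisimple over $\mathfrak h$ and locally finite over $\mathfrak b$. It has a maximal weight, so $K''\ne\mathfrak n_-K''$. This contradicts Lemma 3.2(ii). $\square$

**Remark 3.5.** For integral $\lambda$ the hypothesis is necessary. If it fails, then $\langle\lambda+\rho,\check\alpha_i\rangle>0$ for a simple root $\alpha_i$. So $M(\lambda)$ has a nonzero quotient that is integrable over the corresponding $\mathfrak{sl}_2$. Then $\mathcal V_\lambda$ maps onto a line bundle on the projective line $X_{s_i}$. Hence $H^1(\operatorname{Ind}_\lambda\mathcal F)\ne0$ for a sufficiently negative line bundle $\mathcal F$ on this line.

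For affine $\mathfrak g$, the only integral antidominant weights of critical level are $-\rho$ and its shifts by characters of $\mathfrak g$. $\square$

## 4. The Localization theorem

Call an antidominant weight $\mu$ *regular* if $w\cdot\mu\le\mu$ holds only for $w=1$. An integral antidominant weight satisfies $w\cdot\mu\ge\mu$ for all $w$. It is therefore regular exactly when $\langle\mu+\rho,\check\alpha_i\rangle<0$ for all $i$.

**Localization theorem 4.1.** *Let $\mu$ be antidominant.*

(i) *If $\mu$ is regular, then $\Gamma$ is an exact and fully faithful functor from $\mathcal D_\mu$-modules to $\operatorname{Mod}(\mathfrak g)$.*

(ii) *Let $\eta$ be a weight with $w\cdot\mu\not\le\eta$ for all $w\in W$. Then $\operatorname{Hom}_{\mathfrak g}(\Gamma\mathcal M,\Gamma\mathcal N)=0$ for every $\mathcal D_\mu$-module $\mathcal M$ and every $\mathcal D_\eta$-module $\mathcal N$.*

We first find the contribution of one Schubert cell.

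**Lemma 4.2.** *Let $\mathcal N$ be a $\mathcal D_\eta$-module whose restriction to $\Omega_w$ is supported on $C_w$. If $w^{-1}\cdot\mu\not\le\eta$, then $H^\bullet(\mathfrak b,\mathcal N(\Omega_w)\otimes\mathbb C_{-\mu})=0$.*

*Proof.* Cohomology commutes with directed unions. So it suffices to treat the $\mathfrak b$-submodule of sections that live on a fixed $X_u$. Let $\mathcal I$ be the ideal of $C_w$ in $\Omega_w\cap X_u$, and filter these sections by the annihilators of the powers of $\mathcal I$. The successive quotients $\mathcal N_k$ are modules over $R=\mathcal O(C_w)$ with a compatible $\mathfrak b$-action, and
$$\mathcal N_k\hookrightarrow\operatorname{Hom}_R(\mathcal I^k/\mathcal I^{k+1},\mathcal N_0).$$

The Lie algebroid $R\widehat\otimes\mathfrak b$ acts on these modules by $(f\otimes\xi)m=f\,(\xi m)$. For $h\in\mathfrak h$, its element $s_h$ defines the zero vector field, so it acts $R$-linearly. By Lemma 1.4 it acts on $\mathcal N_0$ by $(w\cdot\eta)(h)$. On the equivariant bundle $\mathcal I^k/\mathcal I^{k+1}$ it acts by the weights of the fiber at $wB$, which lie in $wQ_+$ by (X1). So its weights on $\mathcal N_k$ lie in $w\cdot\eta-wQ_+$.

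The bracket with $s_h$ maps $R\widehat\otimes\mathfrak b$ into the kernel of the anchor map. This kernel is a bundle with fiber $\mathfrak b\cap\operatorname{Ad}_w\mathfrak b$, on which the weights of $s_h$ lie in $wQ_+$.

The complex $\Lambda^\bullet\mathfrak b^*\otimes\mathcal N_k\otimes\mathbb C_{-\mu}$ is the cochain complex of the algebroid. We conclude that the Lie derivative along $s_h$ acts locally finitely on it, with generalized weights in
$$w\cdot\eta-\mu-wQ_+=w(\eta-w^{-1}\cdot\mu-Q_+).$$
This countable set does not contain $0$. So the Lie derivative is invertible for a suitable $h$. By Cartan's formula it is also homotopic to zero. Hence the complex is acyclic for every $k$. $\square$

*Proof of Theorem 4.1.* We treat both parts together, putting $\eta=\mu$ in case (i). Let $\mathcal N$ be a $\mathcal D_\eta$-module supported on a Schubert variety, and let $\mathcal F$ be coherent. Consider the maps
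$$\operatorname{Ext}^i_{\widetilde{\mathcal D}}(\operatorname{Ind}_\mu\mathcal F,\mathcal N)\longrightarrow\operatorname{Ext}^i_{\mathfrak g}(\Gamma\operatorname{Ind}_\mu\mathcal F,R\Gamma\mathcal N).\tag{4.3}$$
By the Koszul resolution that follows Lemma 1.2, the left side is the $\mathfrak h$-cohomology of $R\operatorname{Hom}_{\mathcal O}(\mathcal F,\mathcal N)\otimes\mathbb C_{-\mu}$. In particular, it vanishes if $\eta\ne\mu$.

*Step 1: the maps (4.3) are bijective if $\mathcal F$ is the structure sheaf of a point.* Twisting by $G$, we may assume that the point is $e$. By (1.1), the right side is then $H^i(\mathfrak b,R\Gamma\mathcal N\otimes\mathbb C_{-\mu})$.

Let $\mathcal N$ be supported on a closed finite union of cells, in which $C_w$ is open. The kernel and cokernel of $\mathcal N\to\mathcal N[\sigma_w^{-1}]$ are supported on the remaining cells. By induction on the number of cells, we may assume that $\mathcal N=\mathcal N[\sigma_w^{-1}]$. Then $R\Gamma\mathcal N=\mathcal N(\Omega_w)$.

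If $w\ne1$, then $\sigma_w$ vanishes at $e$ and is invertible on $\mathcal N$, so the left side of (4.3) is zero. The right side is zero by Lemma 4.2. In case (ii), both sides also vanish for $w=1$.

There remains the case $w=1$, $\eta=\mu$. By (X4), $\mathcal N$ is a comodule over $\mathrm U\mathfrak n_-$, and the Leibniz rule makes it a Hopf module. The fundamental theorem on Hopf modules gives $\mathcal N=M(\mu)\otimes V$, where $V$ is the space of sections living on $e$. As a cofree comodule, $\mathcal N$ is injective among $\mathcal O$-modules supported at $e$. By the Artin–Rees lemma it is injective among all $\mathcal O$-modules.

So (4.3) is obtained by applying $H^\bullet(\mathfrak h,-\otimes\mathbb C_{-\mu})$ to the inclusion
$$V\longrightarrow\Lambda^\bullet\mathfrak n^*\otimes M(\mu)\otimes V$$
of the highest weight vectors. All weights of the cokernel are smaller than $\mu$, so (4.3) is bijective.

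*Step 2: if $\mathcal N$ is generated by a coherent subsheaf, both sides of (4.3) have countable dimension.* Such an $\mathcal N$ is a countable union of coherent sheaves. For the right side, use Lemma 1.3. For the left side, note that $\operatorname{Ext}^i_{\mathcal O}(\mathcal F,\mathcal N)$ is a countable direct limit of Ext groups between coherent sheaves on projective varieties.

*Step 3: for such $\mathcal N$, the maps (4.3) are bijective for all coherent $\mathcal F$.* Choose an injective resolution $\mathcal N\to\mathcal J$ of $\widetilde{\mathcal D}$-modules. Its terms are injective $\mathcal O$-modules, because $\widetilde{\operatorname{Ind}}$ is exact. So $\Gamma\mathcal J$ computes $R\Gamma\mathcal N$. Choose an injective resolution $\Gamma\mathcal J\to J$ of $\mathfrak g$-modules, and put
$$\Phi(\mathcal F)=\operatorname{Cone}\bigl(\operatorname{Hom}(\operatorname{Ind}_\mu\mathcal F,\mathcal J)\to\operatorname{Hom}(\Gamma\operatorname{Ind}_\mu\mathcal F,J)\bigr).$$
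By Theorem 3.1, $\Phi$ takes short exact sequences of sheaves to short exact sequences of complexes.

We show that $\Phi(\mathcal F)$ is acyclic, by induction on $d=\dim\operatorname{supp}\mathcal F$. Step 1 gives the case $d=0$. For $d>0$, the functors $H^i\Phi$ factor through the Serre quotient of the sheaves of dimension $\le d$ by those of dimension $<d$. Every object of this quotient has finite length. Its simple objects are the sheaves $\mathcal O_Y$, for irreducible subvarieties $Y$ of dimension $d$, and $\operatorname{End}\mathcal O_Y=\mathbb C(Y)$ there.

Thus $H^i\Phi(\mathcal O_Y)$ is a vector space over $\mathbb C(Y)$. This field has uncountable dimension over $\mathbb C$. By Step 2 the vector space is zero, which completes the induction.

*Step 4: conclusion.* The module $\operatorname{Ind}_\mu\mathcal F$ is generated by $\mathcal F$, and $\Gamma\operatorname{Ind}_\mu\mathcal F$ is finitely generated by Lemma 1.3. Passing to unions, we find that (4.3) is bijective for $i=0$ and every $\mathcal N$. Any $\mathcal D_\mu$-module $\mathcal M$ is the cokernel of a map between direct sums of modules $\operatorname{Ind}_\mu\mathcal F$. Since $\Gamma$ is exact and commutes with direct sums, we obtain
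$$\operatorname{Hom}_{\widetilde{\mathcal D}}(\mathcal M,\mathcal N)=\operatorname{Hom}_{\mathfrak g}(\Gamma\mathcal M,\Gamma\mathcal N).$$
This proves both parts. $\square$

**Remark 4.4.** In indefinite type, the image of $\Gamma$ need not be closed under submodules. The delta-module at $e$ is simple, whereas $M(\mu)$ can be reducible for regular antidominant $\mu$. $\square$

## 5. Translation functors

Let $\lambda$ and $\mu$ be integral antidominant weights such that $\nu=\mu-\lambda$ is dominant. The main example is $\mu=-\rho$, where $\lambda$ may be any integral antidominant weight. The functor
$$\Theta:\ \mathcal M\mapsto\mathcal M\otimes_{\mathcal O}\mathcal L_\nu$$
is an equivalence between $\mathcal D_\lambda$-modules and $\mathcal D_\mu$-modules.

For a $\mathfrak g$-module $V$, let $\operatorname{pr}_\mu V$ be the sum of the images of all homomorphisms $\Gamma\mathcal M'\to V$, where $\mathcal M'$ is a $\mathcal D_\mu$-module. If $\dim\mathfrak g<\infty$, this is the submodule on which the center acts as it does on $M(\mu)$. Define the translation functor by
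$$\theta(V)=\operatorname{pr}_\mu(V\otimes L(\nu)).$$
Proposition 5.2 compares it with the definition by means of the Casimir operator.

By Theorem 3.1, the functor $\Gamma$ on $\mathcal D_\mu$-modules preserves all colimits. So it has a right adjoint $\Delta_\mu$.

**Theorem 5.1.** (i) *For every $\mathcal D_\lambda$-module $\mathcal M$ there is a natural isomorphism*
$$\theta(\Gamma\mathcal M)\simeq\Gamma(\Theta\mathcal M),$$
*and both sides are exact in $\mathcal M$.*

(ii) *Let $\lambda$ be regular, and restrict $\theta$ to the full subcategory of modules $\Gamma\mathcal M$. Then $\theta$ has the right adjoint $\Gamma\circ\Theta^{-1}\circ\Delta_\mu$. If $\mu$ is also regular, $\theta$ is an equivalence onto the corresponding subcategory for $\mu$.*

*Proof.* Choose an increasing exhaustive $B$-stable filtration of $L(\nu)$ with one-dimensional quotients, starting with the highest weight line. As in [BB], it induces an exhaustive filtration of the sheaf $\mathcal M\otimes L(\nu)$ by $\mathfrak g$-stable $\mathcal O$-submodules. The first step is $\Theta\mathcal M$. The other quotients are the $\mathcal D_{\lambda+\nu'}$-modules $\mathcal M\otimes\mathcal L_{\nu'}$, where $\nu'<\nu$ is a weight of $L(\nu)$.

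Therefore $(\Gamma\mathcal M\otimes L(\nu))/\Gamma(\Theta\mathcal M)$ has an exhaustive filtration whose quotients embed in the modules $\Gamma(\mathcal M\otimes\mathcal L_{\nu'})$. For all $w\in W$ we have
$$\lambda+\nu'<\mu\le w\cdot\mu .$$
By Theorem 4.1(ii), no finitely generated module $\Gamma\operatorname{Ind}_\mu\mathcal F$ maps nontrivially to these quotients. So every homomorphism from it to $\Gamma\mathcal M\otimes L(\nu)$ lands in $\Gamma(\Theta\mathcal M)$. By Theorem 3.1, every $\Gamma\mathcal M'$ is a quotient of a sum of such modules. This gives the isomorphism in (i), and Theorem 3.1 also gives exactness.

Part (ii) follows from (i) and Theorem 4.1(i). $\square$

Now let $\mathfrak g$ be affine, with primitive positive imaginary root $\delta$. The Casimir operator acts on all smooth modules. Let $\theta_{\rm Cas}(V)\subset V\otimes L(\nu)$ be its generalized eigenspace for the eigenvalue that it takes on $M(\mu)$; compare [DGK].

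**Proposition 5.2.** *Let $\mathcal M$ be a $\mathcal D_\lambda$-module. If $\mu$ has noncritical level, then $\theta_{\rm Cas}(\Gamma\mathcal M)=\Gamma(\Theta\mathcal M)$. If $\mu=-\rho$, then $\theta_{\rm Cas}(\Gamma\mathcal M)$ has a natural increasing exhaustive filtration whose $n$-th quotient, for $n\ge0$, is a sum of $\dim L(\nu)_{\nu-n\delta}$ copies of $\Gamma(\Theta\mathcal M)\otimes\mathbb C_{-n\delta}$.*

*Proof.* The Casimir operator is $G$-invariant. So it acts by the scalar $|\eta+\rho|^2-|\rho|^2$ on $\mathcal V_\eta$, and hence on every $\mathcal D_\eta$-module.

Filter $\mathcal M\otimes L(\nu)$ as above, adding one weight space of $L(\nu)$ at a time. The generalized eigensheaf retains exactly the quotients $\mathcal M\otimes\mathcal L_{\nu-\beta}$ for which
$$(\beta,\beta)-2(\mu+\rho,\beta)=0 .$$
For $\beta\in Q_+$ we have $(\beta,\beta)\ge0$ and $(\mu+\rho,\beta)\le0$. So the equation forces $\beta=n\delta$, with $n=0$ unless $\mu$ is critical. The retained quotients are the sheaves $\Theta\mathcal M\otimes\mathbb C_{-n\delta}$. They have no higher cohomology by Theorem 3.1, so we may take global sections of the filtration. $\square$

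Thus at the critical level the algebraic functor is an infinite extension of shifts of the geometric one.

Finally, for arbitrary $\mathfrak g$, we translate from $-\rho$ to the dominant side, which in the affine case means positive level. Let $\mathbb X$ be Kashiwara's thick flag manifold of conjugates of $\mathfrak b_-$. It is covered by the charts $wN$, $w\in W$.

For a $\mathfrak g$-module $V$ and a weight $\zeta$, let $\operatorname{Loc}_\zeta V$ be the complex of sheaves of coinvariants on $\mathbb X$. On the chart $wN$ it is
$$C_\bullet(\mathfrak b_-,\mathcal O(wN)\otimes V\otimes\mathbb C_{-\zeta}),$$
where $\xi\in\mathfrak b_-$ acts on $V$ at the point $g$ as $\operatorname{Ad}_g\xi$. For a dominant integral weight $\nu$, let $\mathcal O_{\mathbb X}(\nu)$ be the quotient of $\mathcal O_{\mathbb X}\otimes L(\nu)$ whose fiber at $g$ is the line of coinvariants of $\operatorname{Ad}_g\mathfrak n_-$.

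**Proposition 5.3.** *Let $V=\Gamma\mathcal M$, where $\mathcal M$ is a $\mathcal D_{-\rho}$-module. For every dominant integral $\nu$, the natural map*
$$\operatorname{Loc}_{\nu-\rho}(V\otimes L(\nu))\longrightarrow\operatorname{Loc}_{-\rho}(V)\otimes\mathcal O_{\mathbb X}(\nu)$$
*is a quasi-isomorphism.*

*Proof.* After twisting $\mathcal M$, it suffices to consider the chart $N$. By Theorem 3.1, both sides are exact functors from $\mathcal D_{-\rho}$-modules to complexes in degrees $\le0$, and they commute with direct sums. Taking a resolution, we may assume that $\mathcal M=\operatorname{Ind}_{-\rho}\mathcal F$, with $\mathcal F$ coherent and $B$-equivariant.

The map is then $N$-equivariant, so it suffices to check its fiber at $1$. There it is surjective, with kernel
$$C_\bullet(\mathfrak b_-,V\otimes\mathfrak n_-L(\nu)\otimes\mathbb C_{\rho-\nu}).$$
The dot-action fixes $-\rho$. So by Proposition 2.2, the generalized weights of $H_\bullet(\mathfrak n_-,V\otimes\mathfrak n_-L(\nu))$ have the form $\nu'-\rho$ with $\nu'<\nu$. Hence the kernel is acyclic. $\square$

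## References

[BB] A. Beilinson, J. Bernstein, *Localisation de $\mathfrak g$-modules*, C. R. Acad. Sci. Paris **292** (1981).

[BD] A. Beilinson, V. Drinfeld, *Quantization of Hitchin's integrable system and Hecke eigensheaves*, preprint.

[BG] A. Beilinson, V. Ginzburg, *Wall-crossing functors and $\mathcal D$-modules*, Represent. Theory **3** (1999).

[DGK] V. Deodhar, O. Gabber, V. Kac, *Structure of some categories of representations of infinite-dimensional Lie algebras*, Adv. Math. **45** (1982).

[DR] G. Dhillon, S. Raskin, *Localization for affine W-algebras*, Adv. Math. (2023).

[FG1] E. Frenkel, D. Gaitsgory, *D-modules on the affine Grassmannian and representations of affine Kac–Moody algebras*, arXiv:math/0303173.

[FG2] E. Frenkel, D. Gaitsgory, *D-modules on the affine flag variety and representations of affine Kac–Moody algebras*, arXiv:0712.0788.

[Ka] V. Kac, *Infinite dimensional Lie algebras*, 3rd ed., Cambridge University Press, 1990.

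[KK] V. Kac, D. Kazhdan, *Structure of representations with highest weight of infinite-dimensional Lie algebras*, Adv. Math. **34** (1979).

[KT1] M. Kashiwara, T. Tanisaki, *Kazhdan–Lusztig conjecture for affine Lie algebras with negative level*, Duke Math. J. **77** (1995).

[KT2] M. Kashiwara, T. Tanisaki, *Kazhdan–Lusztig conjecture for symmetrizable Kac–Moody Lie algebras III*, arXiv:math/9812053.

[Ku] S. Kumar, *Kac–Moody groups, their flag varieties and representation theory*, Birkhäuser, 2002.

[MP] A. Moy, G. Prasad, *Unrefined minimal K-types for p-adic groups*, Invent. Math. **116** (1994).

[RY] S. Raskin, D. Yang, *Affine Beilinson–Bernstein localization at the critical level*, arXiv:2203.13885.

[Y] D. Yang, *Categorical Moy–Prasad theory*, arXiv:2104.12917.
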